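\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.85in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\SL}{SL(2,\mathbb{Z})}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\Sigma}

\begin{document}
\title{Almost all minimal origamis lie in two $\SL$-orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aougab, Menasco and Nieland constructed factorially many minimal origamis, the square-tiled surfaces dual to minimally-intersecting filling pairs whose crossings all have the same sign, and asked how such surfaces fall into $\SL$-orbits. We show that in large genus $g$, two orbits contain all but a super-polynomially small proportion of them. More generally, the monodromy group and the spin parity determine the orbit of almost every origami in $\cH(2g-2)$ with $2g-1$ squares, and there are exactly four giant orbits. A similar classification holds for every distribution of the cone angle among a small number of vertices.
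\end{abstract}

\maketitle

\section{Introduction}

Two simple closed curves that fill the closed orientable surface $S_g$ must cross at least $2g-1$ times. Suppose that they cross exactly this often, and always with the same sign. The dual cell structure then tiles $S_g$ by $n=2g-1$ squares, giving an origami in the stratum $\cH(2g-2)$ with one horizontal and one vertical cylinder. Following \cite{AMN}, we call such a surface a \textit{minimal origami}.

Aougab and Huang \cite{AH} found exponentially many minimally-intersecting filling pairs, and Jeffreys \cite{J} constructed single-cylinder origamis in all components of strata. Aougab, Menasco and Nieland \cite{AMN} built factorially many minimal origamis. They computed $\SL$-orbits in low genus, and conjectured that the number $N_g$ of orbits containing a minimal origami grows super-exponentially. Aougab, Friedman-Brown, Jeffreys and Ma \cite{AFJM} then studied two invariants of these orbits, the monodromy group and the spin parity.

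We prove that these two invariants are almost always complete. Write $\Sym_n$ and $A_n$ for the symmetric and alternating groups.

\begin{theorem}\label{main}
Let $g$ be sufficiently large and let $n=2g-1$. There are four $\SL$-orbits that together contain all but a proportion $\exp(-(\log n)^{3/2})$ of the origamis in $\cH(2g-2)$ with $n$ squares. For each spin parity, one of them has monodromy group $A_n$ and size $(\frac14+o(1))(n-1)!$, and one has monodromy group $\Sym_n$ and size $(\frac34+o(1))(n-1)!$.

The two orbits with monodromy group $A_n$ contain all but a proportion $\exp(-(\log n)^{3/2})$ of the minimal origamis of genus $g$.
\end{theorem}

Thus the typical behavior is the opposite of what the conjecture suggests. We do not decide the conjecture as literally stated, since the exceptional set could still meet super-exponentially many orbits. The explicit family of \cite{AMN} is also too sparse for the theorem to apply to it.

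\subsection{Square-tiled surfaces}

Classifying the $\SL$-orbits of origamis is a basic problem in Teichm\"uller dynamics. For primitive origamis it was solved in $\cH(2)$ by Hubert--Leli\`evre \cite{HL} and McMullen \cite{Mc}, and in the Prym loci of $\cH(4)$ and $\cH(6)$ by Lanneau--Nguyen \cite{LN1,LN2}. Conjectures of Zmiaikou and of Delecroix--Leli\`evre predict that, in some further strata of small genus, a few invariants such as the monodromy group suffice; see \cite{JM} for a recent account. These statements fix the stratum and let the number of squares grow. Our result concerns the opposite regime, in which the genus is close to the largest that the number of squares allows.

\begin{theorem}\label{general}
Let $n$ be sufficiently large, and let $\kappa=(\kappa_1,\dots,\kappa_k)$ be a partition of $n$ with $n-k$ even and $k\le\sqrt{\log n}$. Consider the origamis with $n$ squares whose vertices have cone angles $2\pi\kappa_1,\dots,2\pi\kappa_k$. All but a proportion $\exp(-(\log n)^{3/2})$ of them lie in four $\SL$-orbits if every $\kappa_i$ is odd, and in two orbits otherwise. These orbits are distinguished by the monodromy group, which is $A_n$ or $\Sym_n$, and in the first case by the spin parity. Each contains a proportion bounded away from zero.
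\end{theorem}

Equivalently, this determines the giant components of the Hurwitz space of degree $n$ covers of elliptic curves with one branch point of type $\kappa$. In group theory it is a statement about Nielsen classes of generating pairs with a prescribed commutator. For the groups $SL(2,\mathbb{F}_p)$, a giant orbit was found by Bourgain, Gamburd and Sarnak \cite{BGS} in the Markoff case, and the classification for large $p$ was recently completed; see Chen \cite{C} and the references there. In that setting the orbit of a single twist can have size a fixed power of the whole space. Here it has size $e^{O(\sqrt{n\log n})}$, while the space has size about $n!$, so a different argument is needed.

We borrow from \cite{BGS} the general plan of alternating horizontal and vertical twists. Our local moves are composed of shears of single cylinders, whose connectivity properties were studied by Delecroix and Legrand-Duchesne \cite{DL}. Such a shear is not an element of $\SL$, and much of the work is to realize enough of them, by the classical device of raising a permutation to a power that kills all but one of its cycles. Cutting and regluing cylinder diagrams to reach a normal form is in the spirit of Kontsevich and Zorich \cite{KZ}.

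\subsection{Outline}

Section 2 fixes notation. In Section 3 we reduce to origamis whose horizontal cylinders have one particular list of lengths, most of them prime. In Section 4 we encode these origamis as pairs of rows and establish their typical properties. Section 5 contains the main construction, which shows that nearby origamis with the same commutator fall into boundedly many orbits. Section 6 makes this statement global, and Section 7 proves the theorems.

\section{Preliminaries}

Permutations are composed from right to left. An origami with $n$ squares is a transitive pair $(a,b)\in\Sym_n^2$ up to simultaneous conjugation, where $a$ and $b$ send a square to its right and upper neighbors. Its \textit{monodromy group} is $\langle a,b\rangle$. Its vertices correspond to the cycles of the \textit{commutator} $c=bab^{-1}a^{-1}$, a cycle of length $j$ giving cone angle $2\pi j$. The action of $\SL$ is generated by the moves
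\[ H(a,b)=(a,ba),\qquad V(a,b)=(ab,b). \]
An orbit of $\langle H,V\rangle$ on $\Sym_n^2$ will be called a \textit{class}. Note that
\begin{equation}\label{rotate}
V^{-1}HV^{-1}(a,b)=(b^{-1},bab^{-1}).
\end{equation}

The moves preserve $\langle a,b\rangle$ and $c$. They also preserve the commutator $\tilde c$ of lifts of $a$ and $b$ to a fixed Schur double cover of $\Sym_n$. This is the lifting invariant of Fried and Serre. Suppose that all cycles of $c$ are odd, and fix the monodromy group to be $A_n$ or $\Sym_n$. Then Serre's parity formula \cite{Se} (see also \cite{EOP}) shows that the two lifts of $c$ correspond to the two spin parities.

Throughout, $n$ is large, implied constants are absolute, and
\[ L=\log n,\qquad d=\lfloor n^{0.01}\rfloor,\qquad P=n/L^{30},\qquad Q=n/L^{3}. \]
A quantity is \textit{negligible} if it is at most $\exp(-\Omega(L^2))$. A cycle is \textit{short} if its length is at most $d$, and \textit{long} otherwise. The \textit{short type} of a permutation is the partition formed by its short cycle lengths. Densities are taken with respect to the uniform measure. We use the following standard facts.

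\begin{enumerate}
\item[(F1)] If $N$ is the number of cycles of a uniform permutation, then $\E\,2^N=n+1$. So $N>L^2$ has negligible probability. The numbers of cycles of lengths $j\le d$ are within total variation distance $n^{-10}$ of independent Poisson variables with means $1/j$ \cite{AT}.
\item[(F2)] If $f:\Sym_n\to\mathbb{R}$ is $\theta$-Lipschitz for the Hamming distance, then $\Pr(|f-\E f|>u)\le 2\exp(-\Omega(u^2/n\theta^2))$ \cite{Mau}.
\item[(F3)] If the first row of a Young diagram has length at least $n-e$, its character depends only on the numbers of cycles of lengths $1,\dots,e$ \cite[I.7]{Mac}.
\item[(F4)] There are constants $\gamma>0$ and $\gamma_0<1$ such that, for a Young diagram with $u$ rows and $v$ columns, $|\chi(z)|/\chi(1)\le\max(u/n,v/n,\gamma_0)^{\gamma|\operatorname{supp}z|}$ \cite{R}.
\item[(F5)] If $c$ has $k$ cycles, then $|\chi(c)|\le 2^kk!$ for every irreducible character $\chi$ of $\Sym_n$ \cite{LaS}. Also $\sum_\chi\chi(1)^{-1}=2+O(1/n)$ \cite{LiS}. The characters of $\Sym_n$ that split over $A_n$, and the spin characters of the double covers of $\Sym_n$ and $A_n$, number $e^{O(\sqrt n)}$ and have degrees $e^{\Omega(n)}$.
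\end{enumerate}

\section{Twisting a random permutation}

We begin with two lemmas on the products $bz$, where $b$ is uniform in $\Sym_n$ and $z$ is uniform in a subgroup $Z$. The first controls the short cycles and the second controls the long ones.

\begin{lemma}\label{short}
Let $Z\le\Sym_n$, and let $\Lambda$ be a union of $Z$-orbits, each of size at least $n^{0.8}$. Let $\mathcal E\subset\Sym_n$ be an event that depends only on the lengths of the short cycles meeting $\Lambda$. Then all but a fraction $e^{-d}$ of the permutations $b$ satisfy
\[ |\Pr\nolimits_z(bz\in\mathcal E)-\Pr(\mathcal E)|\le n^{-0.05}. \]
In particular, for all but this fraction of $b$, with probability at least $n^{-0.02}$ over $z$ no short cycle of $bz$ meets $\Lambda$.
\end{lemma}

\begin{proof}
We may use $zb$, which is conjugate to $bz$ by $z$. Put $F(b)=\Pr_z(zb\in\mathcal E)$. Let $w_b(x)$ be the probability that $x$ lies on a short cycle of $zb$ meeting $\Lambda$.

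Take independent $z_1,\dots,z_d\in Z$. For each $i$ in turn, follow $x$ for at most $d$ steps under $z_ib$, revealing the values of $b$ as they are needed. Let $R$ consist of $x$ and the arguments and values revealed before trial $i$, so that $|R|=O(d^2)$. Suppose that trial $i$ finds a short cycle meeting $\Lambda$. If it reveals nothing new, then $z_i$ maps a point of $R\cap\Lambda$ into $R$, which has conditional probability at most $|R|^2n^{-0.8}$. Otherwise $z_i$ maps the last newly revealed value into $R$, which has conditional probability $O(d|R|/n)$. Hence $\E\,w_b(x)^d\le n^{-0.75d}$. Outside a set of density $n^{1-0.05d}$ we therefore have $w_b(x)\le n^{-0.7}$ for all $x$.

If $zb$ and $z\hat b$ have different short cycles meeting $\Lambda$, one of these cycles contains a point where $b$ and $\hat b$ differ. So $F$ is $2n^{-0.7}$-Lipschitz off the exceptional set. Extend it from there to a function $\Sym_n\to[0,1]$ with the same Lipschitz constant, and apply (F2), noting that $\E F=\Pr(\mathcal E)$. The last assertion follows because, by (F1), a uniform permutation has no short cycle with probability $\Omega(1/d)$.
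\end{proof}

\begin{lemma}\label{long}
Let $Z\le A_n$, and suppose that all but a fraction $\theta$ of its elements move at least $s$ points. Let $e\le n^{0.999}$. Let $\varphi,\varphi'\le M$ be the densities of two conjugation-invariant laws that are supported on the same coset of $A_n$ and give the same joint distribution to the numbers of cycles of lengths $1,\dots,e$. Then
\[ \E_b\big(\E_z(\varphi-\varphi')(bz)\big)^2\le M^2\big(\theta+\exp(-\gamma es/n)\big). \]
\end{lemma}

\begin{proof}
Averaging over $Z$ is an orthogonal projection, so the left side equals
\[ \sum_\chi|\langle\varphi-\varphi',\chi\rangle|^2\,\E_z\chi(z)/\chi(1). \]
By (F3), the coefficient vanishes when the first row of the Young diagram has length at least $n-e$. Since $\varphi-\varphi'$ is supported on one coset, it also vanishes for the transposed diagrams. Apply (F4) to the remaining terms.
\end{proof}

Write $\cU^\epsilon$ for the uniform law on permutations of sign $\epsilon$. We identify a cycle type with the uniform law on its conjugacy class.

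\begin{proposition}\label{reduction}
Let $\lambda$ be the type of an even permutation with at most $4L^{12}$ cycles, all of them long, whose lengths include at least $L^{12}$ distinct primes that are at least $P$. Let $\cX$ be a union of classes of transitive pairs. If $\cX$ has negligible measure under $\lambda\times\cU^+$ and $\lambda\times\cU^-$, then $\cX$ has density at most $\exp(-\Omega(L^{5/3}))$ in $\Sym_n^2$.
\end{proposition}

\begin{proof}
For conjugation-invariant laws $\cA$ and $\cB$, let $\pi(\cA,\cB)$ be the measure of $\cX$ under $\cA\times\cB$. By \eqref{rotate}, $\pi$ is symmetric. For fixed $a$, the set $\{b:(a,b)\in\cX\}$ is invariant under right multiplication by $Z=\langle a^2\rangle$. This has two consequences.

First, suppose that under $\cA$, with negligible exceptions, a permutation has $k$ cycles of distinct odd prime lengths at least $s$. Lemma \ref{long} applies with $\theta=s^{-k}$. For laws $\cB,\cB'$ as in that lemma, it gives
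\begin{equation}\label{compare}
|\pi(\cA,\cB)-\pi(\cA,\cB')|\le M\big(s^{-k}+\exp(-\gamma es/n)\big)^{1/2}+\text{negligible}.
\end{equation}

Second, let $\mathcal E$ be a union of conjugacy classes, and suppose that $\Pr_z(bz\in\mathcal E)\ge n^{-0.03}$ for all $(a,b)\in\cX$ outside a set of $\cA\times\cU^\delta$-measure $\eta$. Averaging over $z$ gives
\begin{equation}\label{transport}
\pi(\cA,\cU^\delta)\le \eta+n^{0.03}\,(\cA\times\cU^\delta)\big(\cX\cap\{b\in\mathcal E\}\big).
\end{equation}

For $k\le L^{13}$ and $e\le n^{0.995}$, define a law $\cA^\epsilon(k,e)$ as follows. Draw a cycle type from $\cU^\epsilon$. If its parts of size at most $e$ have sum greater than $n/2$, which is negligibly likely by (F1), leave it unchanged. Otherwise keep those parts, and replace the others by a uniformly random set of $k$ or $k+1$ primes in $[P,2P]$ together with one remaining part. The number of primes is chosen to preserve the sign. Finally, take a uniform permutation of the resulting type.

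The probability that the parts of size at most $e$ form a given partition $\nu$ is at most $2/z_\nu$, where $z_\nu$ is the centralizer order. There are at least $P/2L$ primes in $[P,2P]$. It follows that $\cA^\epsilon(k,e)$ has density at most $n\exp(O(k\log L))$.

\smallskip\noindent\textit{Step 1: gaining cylinders.} Put $t=\lceil L^{2/3}\rceil$. Let $\cA_0^\delta$ be $\cU^\delta$ conditioned on having $t$ cycles of distinct prime lengths in $[d/2,d]$. With negligible exceptions, the cycles of $a$ of length at least $n^{0.9}$ cover a set $\Lambda$ of at least $n/2$ points. By (F1), a uniform permutation has $t$ cycles of distinct prime lengths in $[d/2,d]$, all meeting $\Lambda$, with probability $n^{-o(1)}$. (The chance that some cycle of length at least $d/2$ avoids $\Lambda$ is $O(2^{-d/2})$.) Lemma \ref{short} now shows that $\cA_0^\delta$ has density at most $n$, and with \eqref{transport} it gives
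\[ \pi(\cU^\epsilon,\cU^\delta)\le n^{0.03}\pi(\cU^\epsilon,\cA_0^\delta)+\text{negligible}. \]

Let $k_j=\lceil L^{1/3+j/2}\rceil$. Put $\cA_1^\epsilon=\cA^\epsilon(k_1,n^{0.995})$, and put $\cA_j^\epsilon=\cA^\epsilon(k_j,d)$ for $2\le j\le24$. By \eqref{compare} with $k=t$, $s=d/2$, $e=n^{0.995}$ and $M=n^{1+o(1)}$,
\[ \pi(\cU^\epsilon,\cA_0^\delta)\le\pi(\cA_1^\epsilon,\cA_0^\delta)+e^{-\Omega(L^{5/3})}\le n\,\pi(\cA_1^\epsilon,\cU^\delta)+e^{-\Omega(L^{5/3})}. \]
Next use \eqref{compare} twice, with $s=P$ and $e=d$. It shows that $\pi(\cA_j^\epsilon,\cU^\delta)$, $\pi(\cA_j^\epsilon,\cA_{j+1}^\delta)$ and $\pi(\cU^\epsilon,\cA_{j+1}^\delta)$ agree up to $e^{-\Omega(L^{11/6})}$. Writing $\cA=\cA_{24}$, it thus suffices to prove that $\pi(\cA^\epsilon,\cU^\delta)\le e^{-\Omega(L^{5/3})}$ for all signs.

\smallskip\noindent\textit{Step 2: removing short cylinders.} For a partition $\nu$ with $|\nu|\le t$, let $\cA_\nu^\epsilon$ and $\cU_\nu^\epsilon$ denote the laws conditioned on short type $\nu$. The condition has probability at least $n^{-2}$, as one sees by completing $\nu$ with one or two long cycles. Let $\cA'$ be $\cA^\epsilon$ or one of the laws $\cA^\epsilon_{\nu'}$. Using \eqref{compare} to replace $\cU_\nu^\delta$ by $\cA_\nu^\delta$, and then to replace $\cA'$ by $\cU^\epsilon$ or $\cU^\epsilon_{\nu'}$, we get
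\begin{equation}\label{swap}
\pi(\cA',\cU_\nu^\delta)\le n^2\pi(\cA_\nu^\delta,\cU^\epsilon)+\text{negligible}.
\end{equation}
Let $x_j$ be the maximum of $\pi(\cA_\nu^\epsilon,\cU^\delta)$ over all signs and all $\nu$ with $|\nu|\le j$.

Draw $a$ from $\cA'$, and let $G$ be the union of its short cycles. With negligible exceptions, $|G|\le dL^2$ and all other cycles have length at least $P$. Apply Lemma \ref{short} with $\Lambda$ the complement of $G$. For all but a negligible set of $b$, with probability at least $n^{-0.02}$ over $z$, the union $G'$ of the short cycles of $bz$ lies in $G$. If $(a,b)$ is transitive, then $G'\ne G$ unless $G$ is empty. There are $n^{o(1)}$ partitions of size at most $t$. So \eqref{transport} and \eqref{swap} give
\[ x_j\le n^3x_{j-1}+\text{negligible}\qquad(1\le j\le t). \]

When $\cA'=\cA^\epsilon$, the probability over $b$ and $z$ that $G$ contains a $bz$-invariant set of more than $t$ points is at most $2\sum_{j>t}(|G|/n)^j\le n^{-0.9t}$. By Markov's inequality, its conditional probability given $b$ is at most $1/n$, outside a set of $b$ of measure $n^{1-0.9t}$. So \eqref{transport} and \eqref{swap} also give
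\[ \pi(\cA^\epsilon,\cU^\delta)\le n^3x_t+e^{-\Omega(L^{5/3})}. \]
Since $n^{3t}=e^{O(L^{5/3})}$, it remains to show that $x_0$ is negligible.

\smallskip\noindent\textit{Step 3: reaching $\lambda$.} By Lemma \ref{short} and \eqref{transport},
\[ \pi(\cA^\epsilon_\emptyset,\cU^\delta)\le n^{0.03}\pi(\cA^\epsilon_\emptyset,\cU_\emptyset^\delta)+\text{negligible}. \]
Take $\delta=+$. In the right side, \eqref{compare} lets us replace $\cU_\emptyset^+$ by $\lambda$, with $k=k_{24}\ge L^{37/3}$ and $M=n^{4L^{12}}$. It then lets us replace $\cA_\emptyset^\epsilon$ by $\cU_\emptyset^\epsilon$, with $k\ge L^{12}$ and $M=\exp(O(L^{37/3}\log L))$. Both errors are negligible, and $\pi(\cU^\epsilon_\emptyset,\lambda)\le n^2\pi(\cU^\epsilon,\lambda)$. Hence $\pi(\cA_\emptyset^\epsilon,\cU^+)$ is negligible for both $\epsilon$.

The move $H$ shows that $\pi(\cA_\emptyset^-,\cU^-)=\pi(\cA_\emptyset^-,\cU^+)$. Finally, the last display and \eqref{swap} bound $\pi(\cA_\emptyset^+,\cU^-)$ by $n^3\pi(\cA_\emptyset^-,\cU^+)$ plus a negligible term.
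\end{proof}

\section{Origamis as pairs of rows}

Label each horizontal edge of an origami by the square above it. The bottom boundaries of the horizontal rings of squares are then the cycles of $a$, and their top boundaries are the cycles of $a'=bab^{-1}=ca$. We will work with $(a,a')$ in place of $(a,b)$.

\subsection{Diagrams} For any pair $p=(a,a')$ of permutations, we call $a$ and $a'$ its first and second \textit{rows}. Primes always refer to the second row. Put $pg=(ag,a'g)$. This operation preserves $c=a'a^{-1}$, and we say that $pg$ is at \textit{distance} $|\operatorname{supp}g|$ from $p$. A \textit{path} is a set of consecutive points on a cycle of one row. We write $(x,y]$ for the path $a(x),a^2(x),\dots,y$, and $|x,y|$ for its size.

A \textit{diagram} is a pair $s=(a,a')$ of conjugate permutations, and a \textit{conjugator} for $s$ is any $b$ with $bab^{-1}=a'$. Call $s$ \textit{flexible} if all its cycle lengths exceed $2$, exactly two of them are even, these two have greatest common divisor $2$, and every other two are coprime. Then $\langle a\rangle$ is the even part of the centralizer of $a$, so conjugators of the same sign differ by a power of $H$.

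Fix a sign $\epsilon$ until the end of Section 6. For a flexible diagram $s$, we write $[s]$ for the class of $(a,b)$, where $b$ is any conjugator of sign $\epsilon$.

Choose a prime $q\in[L^9,2L^9]$. Let $K$ be $q\lceil L^3\rceil$ or $q\lceil L^3\rceil+1$, whichever has the parity of $n$. An \textit{admissible type} is a list of distinct primes $p_0\in[Q,2Q]$ and $p_1,\dots,p_K\in[P,2P]$, none of which divides the even number $n-2p_0-p_1-\dots-p_K$. A diagram of this type has the following cycles in its first row:
\begin{itemize}
\item \textit{spare cylinders} $C_0,C_1,\dots,C_K$, of lengths $2p_0,p_1,\dots,p_K$;
\item one \textit{main cylinder} $W$, of length $(1-o(1))n$.
\end{itemize}
The corresponding cycles of the second row are $C_i'$ and $W'$. Such a diagram is flexible.

If all the primes but one have been chosen, the divisibility conditions exclude only $L^{O(1)}$ values of the last, provided that it has to avoid one residue class modulo each of the others. So admissible types exist, and any one entry of an admissible type can be replaced by a new prime. Fix an admissible type $\lambda$. It satisfies the hypotheses of Proposition \ref{reduction}.

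\subsection{Crossings} Divide the indices $1,\dots,q\lceil L^3\rceil$ into \textit{blocks} of size $q$. Fix an admissible diagram $s$, a block, and $k\in\{3,4\}$. Put $m=q-k$, and let $D_1,\dots,D_m$ be the first $m$ cylinders of the block.

A \textit{$k$-crossing} is a sequence of points
\[ y_0\in W\cap D_m',\qquad y_1,\dots,y_{k-1}\in W\cap W',\qquad y_k\in W'\cap D_1 \]
such that
\[ \ell_i:=|y_{i-1},y_i|=|y_i,y_{i+1}|'\quad(1\le i<k),\qquad \ell_1+\dots+\ell_{k-1}<|W|. \]
We call $y_1,\dots,y_{k-1}$ its \textit{inner points}. A \textit{route} is a choice of points $x_i\in D_{i-1}'\cap D_i$ for $2\le i\le m$. A crossing and a route determine the $q$-cycle
\[ \sigma=(y_0\ y_1\ \cdots\ y_k\ x_2\ \cdots\ x_m). \]
A conjugator can be prescribed freely at one point of each cylinder. Hence some conjugator has $\sigma$ as a cycle, and we can choose its sign by rotating $C_0$. Geometrically, $\sigma$ is a vertical cylinder that crosses $W$ exactly $k$ times and each $D_i$ once.

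The route is \textit{clean} for the crossing if some conjugator $b$ of sign $\epsilon$ has $\sigma$ as a cycle and has no other cycle of length divisible by $q$. In that case $\sigma^{-1}$ is a power of $b$, so
\begin{equation}\label{shear}
(a\sigma^{-1},b)\in[s].
\end{equation}
The pair $(a\sigma^{-1},b)$ has diagram $s\sigma^{-1}$. The cycles in its first row are the paths $(y_{i-1},y_i]$ for $1\le i<k$, closed up, the spare cylinders other than the $D_i$, and one cycle of length
\[ \ell_k:=|W|+|D_1|+\dots+|D_m|-\ell_1-\dots-\ell_{k-1}. \]
We call the crossing \textit{flexible} if $s\sigma^{-1}$ is flexible. This does not depend on the route.

\subsection{Good diagrams} Suppose that $x,y,z\in W\cap W'$ occur in this cyclic order in both rows. Then the $3$-cycle $(x\ y\ z)$ is called a \textit{switch}. Multiplying by it interchanges the adjacent paths $(x,y]$ and $(y,z]$, and does the same in the second row.

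An admissible diagram $s$ is \textit{good} if it has the following properties, for every block.

\begin{enumerate}
\item[(G1)] Paths $I$ and $I'$ in the two rows, each with at least $n^{0.99}$ points, meet in $(1\pm n^{-0.1})|I||I'|/n$ points.
\item[(G2)] For every crossing, at least two thirds of the routes are clean.
\item[(G3)] For every switch $(x\ y\ z)$ with $|x,z|+|x,z|'\le0.99|W|$, there is a point $w\in W\cap W'$ with $|z,w|,|z,w|'\le n/1000$ such that $x,w$ are the inner points of a flexible $3$-crossing of $s$, and $z,y$ are the inner points of a flexible $3$-crossing of $s(x\ y\ w)$.
\item[(G4)] Let $I\subset W$ and $I'\subset W'$ be paths with $100Q$ points. Let $\ell$ be a prime in $[P,2P]$ or twice a prime in $[Q,2Q]$, where the prime is not among $p_0,\dots,p_K$. Then there is a flexible $4$-crossing with $\ell_2=\ell$ and $\ell_1,\ell_3\ge Q$, such that $I$ contains the path from $y_0$ to $y_3$ and $I'$ contains the path from $y_1$ to $y_4$.
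\end{enumerate}

\begin{lemma}\label{good}
A uniformly random diagram of a given admissible type is good with probability at least $1-\exp(-L^5)$.
\end{lemma}

\begin{proof}
Fix $a$. The second row is obtained by assigning the points to the positions on its cycles by a uniformly random bijection. Each property consists of $n^{O(1)}$ instances, so we may treat one instance at a time. Property (G1) follows from the hypergeometric tail bound.

For (G3) and (G4) we make $\sqrt n$ successive trials, each revealing at most five new values of the bijection. It suffices to show that each succeeds with conditional probability $L^{-O(1)}$.

\smallskip\noindent\textit{Proof of} (G3). Condition on the positions of $x,y,z$. Write $i=|z,w|$ and $j=|z,w|'$, and restrict both to $[n/2000,n/1000]$. The two desired crossings have
\[ (\ell_1,\ell_2)=(|x,z|'+j,\ |x,z|+i)\qquad\text{and}\qquad(\ell_1,\ell_2)=(|x,y|'+j,\ |x,y|+i). \]
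For each of them, $\ell_1+\ell_2+\ell_3$ is a fixed even number. The crossing is therefore flexible provided that $\ell_1,\ell_2,\ell_3$ are pairwise coprime and are prime to $p_0,\dots,p_K$.

For the two crossings together, pairwise coprimality excludes at most $2$ classes of $(i,j)$ modulo $2$, and at most $6$ classes modulo each odd prime. Fix an allowed class modulo $6$. Since $6\sum_{p\ge5}p^{-2}<0.55$, and the conditions at $p_0,\dots,p_K$ exclude a proportion $O(K/P)$, a positive proportion of the pairs $(i,j)$ is allowed. So there are $\Omega(n)$ values of $i$ that each have $\Omega(n)$ allowed values of $j$.

The pair $(i,j)$ determines the first-row positions of the two starting points $y_0$, and the second-row positions of the two end points $y_3$. For fixed $i$, each of these four positions is an injective function of $j$. The two starting points are distinct, since the first lies $|x,z|'+j$ steps before $x$, while the second lies in $(y,z]$ or fewer than $|x,y|'+j$ steps before $x$. The two end points are distinct, since they lie $|x,z|+i$ and $|x,y|+i$ steps after $w$.

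In a trial, choose a suitable $i$ for which $w=a^i(z)$ is unrevealed, and reveal $j$. With probability $\Omega(1)$, the pair $(i,j)$ is allowed and the four positions are unrevealed. With probability $\Omega((P/n)^4)$, the starting points then lie in $D_m'$ and the end points lie in $D_1$.

\smallskip\noindent\textit{Proof of} (G4). Choose $y_1$ in the middle third of $I$, with $y_1$ and $y_2=a^\ell(y_1)$ unrevealed. We ask successively that:
\begin{itemize}
\item $y_1$ lies in the middle third of $I'$;
\item $\ell_1=|y_1,y_2|'$ is a prime in $[5Q,10Q]$;
\item for $y_3=a'^{\,\ell}(y_2)$, the number $\ell_3=|y_2,y_3|$ is another prime in $[5Q,10Q]$, and $\ell_4$ is divisible by none of $\ell_1,\ell_3,p_0,\dots,p_K$ or the odd prime factor of $\ell$;
\item $y_0=a^{-\ell_1}(y_1)$ lies in $D_m'$, and $y_4=a'^{\,\ell_3}(y_3)$ lies in $D_1$.
\end{itemize}
The divisibility conditions exclude $L^{O(1)}$ values of $\ell_3$. Asking that each position to be examined is unrevealed excludes $O(\sqrt n)$ values at each step. So each request is met with probability $L^{-O(1)}$. Here $\ell_1+\ell_2+\ell_3+\ell_4$ is odd, so exactly one of $\ell_2$ and $\ell_4$ is even. Hence the crossing is flexible.

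\smallskip\noindent\textit{Proof of} (G2). Generate $a'$ by choosing $b$ uniformly of sign $\epsilon$. Fix a $q$-cycle $\sigma$ supported in $W\cup D_1\cup\dots\cup D_m$, and condition on $\sigma$ being a cycle of $b$. Then $b=\sigma b_0$, where $b_0$ is uniform of sign $\epsilon$ on the other $n-q$ points. Lemmas \ref{short} and \ref{long}, with the same proofs, apply to the symmetric group on these points. Let $Z$ be generated by the square of the cycle $C_0$ and by the cycles $C_i$, $i\ge1$, outside the block. Every $bz$ with $z\in Z$ is a conjugator of sign $\epsilon$ containing $\sigma$.

The probability that $b_0z$ has an invariant set of at least $q$ points disjoint from $C_0$ is at most
\[ 2\sum_{j\ge q}(1-2L^{-3})^j\le\exp(-1.5L^6). \]
Combine this with Markov's inequality and with Lemma \ref{short} for $\Lambda=C_0$. Outside a set of $b_0$ of measure $\frac12\exp(-L^6)$, with probability at least $n^{-0.03}$ over $z$, the short cycles of $b_0z$ cover fewer than $q$ points.

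Let $\varphi$ be the density of $\cU^\epsilon$ conditioned on this event. Define $\varphi'$ by keeping the short cycles and replacing the long ones by two or three long cycles of lengths prime to $q$, preserving the sign. Both densities are at most $n^5$. Apply Lemma \ref{long} with $e=d$, $s=P$ and $\theta=P^{-q}$, and then Chebyshev's inequality. Outside a set of $b_0$ of measure $\exp(-L^6)$, we obtain $\E_z\varphi'(b_0z)>0$. For such $b_0$, some $b_0z$ has no cycle of length divisible by $q$.

Now fix the points $y_0,\dots,y_k$. There are $\prod_{i\ge2}|D_i|$ candidates for $(x_2,\dots,x_m)$. Each resulting $\sigma$ is a cycle of $b$ with probability at most $2n^{-q}$. If $\sigma$ is a cycle of some conjugator of a diagram, then it is a cycle of a fraction $(|W|\prod_i|D_i|)^{-1}$ of the conjugators of sign $\epsilon$. So the expected number of unclean routes, counted as zero when the $y_i$ are not a crossing, is at most
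\[ \exp(-L^6)\cdot2n^{-q}\,|W|\prod_{i=1}^m|D_i|\prod_{i=2}^m|D_i|\ \le\ \exp(-L^6)\prod_{i=2}^m\frac{|D_{i-1}||D_i|}{n}. \]
Under (G1), the number of routes is at least half of the last product. Markov's inequality completes the proof.
\end{proof}

Call a diagram $s_0$ of type $\lambda$ \textit{stable} if every admissible diagram within distance $L^3$ of $s_0$, whose type differs from $\lambda$ in at most $L^3$ entries, is good. There are $e^{O(L^4)}$ such types. Each has at most $e^{O(L^3)}$ times as many diagrams as $\lambda$, and a ball of radius $L^3$ contains $e^{O(L^4)}$ pairs. By Lemma \ref{good},
\begin{equation}\label{stable}
\text{all but a fraction }\exp(-L^5/2)\text{ of the diagrams of type }\lambda\text{ are stable.}
\end{equation}

\section{The main construction}

Fix a stable diagram $s_0$. Every admissible diagram in this section lies within distance $O(L^2)$ of $s_0$, and its type differs from $\lambda$ in $O(L^2)$ entries. All of them are therefore good.

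\begin{lemma}\label{common}
Let $s$ and $\tilde s$ have the same cylinders $D_i$ and $D_i'$, and take a flexible $k$-crossing of each. Suppose that for every route the associated $q$-cycles satisfy $\tilde s=s\sigma^{-1}\tilde\sigma$. Then $[s]=[\tilde s]$.
\end{lemma}

\begin{proof}
By (G2), some route is clean for both crossings. By \eqref{shear}, both $[s]$ and $[\tilde s]$ equal the class of the flexible diagram $s\sigma^{-1}=\tilde s\tilde\sigma^{-1}$.
\end{proof}

\begin{lemma}\label{switch}
A switch $(x\ y\ z)$ of $s$ satisfies $[s(x\ y\ z)]=[s]$ in each of the following cases:
\begin{enumerate}
\item $|x,z|+|x,z|'\le0.99|W|$;
\item $|x,y|$, $|y,z|$, $|x,y|'$ and $|y,z|'$ are all at least $n/L^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(v,x,w,u)$ is a flexible $3$-crossing, and that $y$ lies between $x$ and $w$ in both rows. Then $(v,x,y,u)$ is a crossing of $s(x\ y\ w)$ with the same lengths $\ell_i$, and $\sigma^{-1}\tilde\sigma=(x\ y\ w)$. So this switch preserves the class, by Lemma \ref{common}.

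In case (1), take $w$ from (G3). The preceding remark applies to the switch $(x\ y\ w)$ of $s$, and then to the switch $(z\ w\ y)$ of $s(x\ y\ w)$. Their product is $(x\ y\ z)$.

In case (2), use (G1) to choose twenty points between $x$ and $y$, the $i$-th lying in the $i$-th twentieth of this path in both rows. Do the same between $y$ and $z$. This cuts the two paths into pieces, in the same order in both rows, each of length at most $|W|/10$ in each row. The desired switch is a product of boundedly many interchanges of adjacent pieces, and each of these falls under case (1).
\end{proof}

\subsection{Changing the main cylinder} A \textit{reversal} of $s$ is a permutation $\mu=(x\ y)(z\ w)$, where the points $x,z,y,w\in W\cap W'$ occur in this cyclic order in the first row and in the opposite cyclic order in the second. Reversals exist by (G1). The diagram $s\mu$ has the same type and the same spare cylinders as $s$.

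\begin{lemma}\label{rigid}
Suppose that $s$ and $\hat s=sg$ have the same spare cylinders, as cycles, in both rows. For every reversal $\mu$ of $s$, the class $[\hat s]$ is $[s]$ or $[s\mu]$.
\end{lemma}

\begin{proof}
The union $M_0$ of the supports of $g$ and $\mu$ lies in $W\cap W'$ and has $O(L^2)$ points.

\smallskip\noindent\textit{Step 1: spreading the points apart.} Cut $W$ and $W'$ into paths of about $4n/L^3$ points, called windows. Discard the $o(1)$ fraction that meet $M_0$. The remaining windows are paths in each of $s$, $s\mu$ and $\hat s$.

For each $x\in M_0$ choose a window in each row, never using a window twice. We require that, in each of the three diagrams, the sum of the distances from $x$ to its two windows differs from $|W|$ by at least $0.03|W|$. This excludes fewer than a fifth of the pairs of windows. By (G1), choose a point $u_x$ in the first thirds of both windows and a point $v_x$ in their last thirds.

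The $3$-cycle $h_x=(x\ u_x\ v_x)$ is a switch of all three diagrams. In each of them, Lemma \ref{switch}(1) applies to it, written either as $(x\ u_x\ v_x)$ or as $(u_x\ v_x\ x)$. This remains true as the other $h_x$ are performed, because together they change the relevant distances by $o(n)$.

With $h=\prod h_x$, we may therefore replace $s$, $\hat s$ and $\mu$ by $sh$, $\hat sh$ and $h^{-1}\mu h$. The switch $h_x$ inserts the path $(u_x,v_x]$ directly after $x$ in each row, and conjugation by $h$ replaces $x$ by $v_x$. So $\mu$ is still a reversal, and consecutive points of the new set $M_0$ are at least $n/L^3$ apart in both rows.

The \textit{pieces} of a set $M\subset W\cap W'$ are the paths between its consecutive points. By (G1), we can find sets $M_0\subset M_1\subset M_2\subset M_3$, all of whose pieces have length at least $n/L^{O(1)}$, such that $M_{i+1}\setminus M_i$ meets the intersection of any first-row piece of $M_i$ with any second-row piece of $M_i$.

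From now on we consider only pairs $sf$, where $f$ is supported on $M_0$ and boundedly many other points of $M_3$. If $f$ is supported on $M_i$, we say that $sf$ has \textit{level} $i$; the pieces of $M_i$ are then still paths of $sf$. The pair has \textit{shape} $(i,j)$ if $W$ and $W'$ split into $i$ and $j$ cycles. Pairs of shape $(1,1)$ are admissible diagrams. If two of them differ by a $3$-cycle, then this $3$-cycle is a switch, so they have the same class by Lemma \ref{switch}(2).

\smallskip\noindent\textit{Step 2: pairs of shape $(2,2)$.} Let $p$ have shape $(2,2)$, with cycles $X,Y$ and $X',Y'$. A transposition $\tau$ on $M_3$ \textit{resolves} $p$ if $p\tau$ has shape $(1,1)$. There are two kinds: the points of $\tau$ lie either in $X\cap X'$ and $Y\cap Y'$, or in $X\cap Y'$ and $Y\cap X'$. Resolutions of the same kind give the same class, since we can change one point at a time and each change is a $3$-cycle. If $p$ has level $2$, both kinds occur. Let $\cD(p)$ be the set of the resulting one or two classes.

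If $r$ has shape $(1,1)$ and $\tau$ is a transposition, then $r\tau$ has shape $(2,2)$ and is resolved by $\tau$. A transposition $\tau'$ disjoint from $\tau$ is a resolution of the other kind exactly when $\tau\tau'$ is a reversal of $r$. We claim that
\begin{equation}\label{claim}
\cD(r\tau_1)=\cD(r\tau_2)\quad\text{if $r$ has level $1$ and $\tau_1,\tau_2$ are transpositions on $M_1$.}
\end{equation}

We will use the fact that, given two nontrivial partitions of a set, some two elements are separated by both. View transpositions as chords of the two rows of $r$. By this fact, there is a transposition $\tau_3$ on $M_2\setminus M_1$ that crosses both $\tau_1$ and $\tau_2$ in the first row.

Fix $i\in\{1,2\}$. Choose two second-row pieces of $M_2$ that are separated by both $\tau_i$ and $\tau_3$. Since $\tau_i$ and $\tau_3$ cross in the first row, all four combinations of their sides occur there. We can thus choose a point of $M_3\setminus M_2$ in each of the two pieces so that the transposition $\tau$ of these points makes both $\tau_i\tau$ and $\tau_3\tau$ reversals of $r$. Then $\tau_i$ and $\tau_3$ are resolutions of $r\tau$ of the same kind. Hence
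\[ \cD(r\tau_i)=\{[r],[r\tau_i\tau]\}=\{[r],[r\tau_3\tau]\}=\cD(r\tau_3), \]
which proves \eqref{claim}.

\smallskip\noindent\textit{Step 3: a path from $s$ to $\hat s$.} We move from $s$ to $\hat s$ by transpositions on $M_0$. At a pair $p\ne\hat s$, write $\hat s=pf$, and multiply $p$ by a transposition $(x\ f(x))$. This reduces the number of transpositions needed to write $f$.

If $p$ has shape $(1,1)$, choose any point $x$ moved by $f$; the next shape is $(2,2)$. If $p$ has shape $(2,2)$, choose $x$ so that $x$ and $f(x)$ lie on different cycles of the first row. This is possible because $\hat s$ has shape $(1,1)$, and the next shape is $(1,1)$ or $(1,3)$. If $p$ has shape $(1,3)$, choose $x$ and $f(x)$ on different cycles of the second row; the next shape is $(2,2)$.

So every second pair on the path has shape $(2,2)$. Two such pairs separated by one of shape $(1,1)$ have the same set $\cD$, by \eqref{claim}. Suppose instead that they are $p\tau_1$ and $p\tau_2$, where $p$ has shape $(1,3)$. Choose a transposition $\tau$ on $M_1\setminus M_0$ that crosses $\tau_1$ and $\tau_2$ in the first row, and that joins a pair of second-row cycles joined by neither $\tau_1$ nor $\tau_2$. Then $p\tau_i\tau$ has shape $(1,1)$, and \eqref{claim} applied to it gives $\cD(p\tau_i)=\cD(p\tau)$ for $i=1,2$.

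Hence $\cD$ is constant along the path. By \eqref{claim}, its first value is $\{[s],[s\mu]\}$. Its last value contains $[\hat s]$.
\end{proof}

By Lemma \ref{rigid}, the set
\[ \cC(s)=\{[s],[s\mu]\} \]
does not depend on the reversal $\mu$. It also takes the same value on any two of our diagrams that have the same spare cylinders.

\subsection{Changing the spare cylinders}

\begin{proposition}\label{local}
If $s_0$ is stable and $\hat s$ is a diagram of type $\lambda$ within distance $O(L^2)$ of $s_0$, then $\cC(\hat s)=\cC(s_0)$.
\end{proposition}

\begin{proof}
Consider diagrams $s$ and $\hat s$ of the same admissible type, starting with $s=s_0$. Call an index $i$ \textit{shared} if they have the same cycles $C_i$ and $C_i'$. All but $O(L^2)$ indices are shared. We will make one more index $i$ shared, while changing each diagram at five points and preserving $\cC$. After $O(L^2)$ repetitions, Lemma \ref{rigid} finishes the proof.

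Choose a block all of whose indices are shared. Choose paths $I\subset W$ and $I'\subset W'$ of $100Q$ points that avoid the points where $s$ and $\hat s$ differ. They are paths in $\hat s$ as well, and are too long to lie in its spare cylinders. Choose a new prime to replace $p_i$ so that the type remains admissible, and let $\ell$ be the corresponding cylinder length. Property (G4) gives a flexible $4$-crossing $(y_0,\dots,y_4)$ with $\ell_2=\ell$. It is a crossing of both $s$ and $\hat s$.

By (G1), choose
\[ z_1\in(y_1,y_2]'\cap C_i,\qquad z_2\in C_i'\cap(y_2,y_3], \]
and put
\[ \tilde s=s\,(y_1\ z_1\ z_2\ y_3\ y_2). \]
In the first row, the path $(y_1,y_2]$ has been closed up into a cycle and $C_i$ has been absorbed into the main cylinder. In the second row, $(y_2,y_3]'$ has been closed up and $C_i'$ has been absorbed. So $\tilde s$ is admissible, with a new $i$-th cylinder of length $\ell$.

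The sequence $(y_0,y_1,z_1,z_2,y_4)$ is a crossing of $\tilde s$, with lengths $\ell_1,|C_i|,\ell_3$. For every route, $\sigma^{-1}\tilde\sigma=(y_1\ z_1\ z_2\ y_3\ y_2)$. Lemma \ref{common} gives $[\tilde s]=[s]$.

Next, choose a reversal $\mu$ of $s$ whose points lie in a path of $W$ disjoint from $I$ and in a path of $W'$ disjoint from $I'$. It is also a reversal of $\tilde s$. The same argument, applied to $s\mu$, gives $[\tilde s\mu]=[s\mu]$. Hence $\cC(\tilde s)=\cC(s)$.

Now perform the same operation on $\hat s$, with the same crossing and its own choice of $z_1,z_2$. The new $i$-th cylinders of the two diagrams coincide, and the previously shared indices remain shared.
\end{proof}

\section{From local to global}

Diagrams of type $\lambda$ are too rare for Proposition \ref{local} to be applied directly along a random walk. We therefore attach such diagrams to almost every pair of even permutations. In this section, $p_0,\dots,p_K$ are the primes of $\lambda$.

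An \textit{opened pair} is a pair of even permutations together with distinguished cycles $C_i$ and $C_i'$, of length $p_i$, in the two rows, for $1\le i\le K$. There are $(n!/2\prod_{i\ge1}p_i)^2$ opened pairs. This is at least the number of diagrams of type $\lambda$, and at most $n^4$ times that number.

\begin{lemma}\label{repair}
There is an absolute constant $C$ such that all but a negligible fraction of the opened pairs lie within distance $CL^2$ of a stable diagram of type $\lambda$.
\end{lemma}

\begin{proof}
With negligible exceptions, an opened pair has the following properties. Each row has at most $L^2$ undistinguished cycles, by (F1). Property (G1) holds. Finally, given $\ell\ge P$, a path of $3\ell$ points in one row, and two paths of $P$ points in the other row, the first path contains two points $\ell$ steps apart that lie respectively in the other two paths. This last property follows from repeated trials, as in Lemma \ref{good}, each succeeding with probability $\Omega((P/n)^2)$.

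A pair with so few undistinguished cycles has at most $4^{L^2}$ choices of distinguished cycles. So, by \eqref{stable}, only a negligible fraction of the opened pairs lie within distance $L^3$ of an unstable diagram. It is thus enough to find some diagram of type $\lambda$ within distance $O(L^2)$.

Choose a representative point on each undistinguished cycle of each row. Let $J$ consist of $0$ and the $O(L^2)$ indices $i$ for which $C_i$ or $C_i'$ contains a representative. For these $i$, we no longer regard $C_i$ and $C_i'$ as distinguished. In each row, the originally undistinguished cycles contain a path of at least $n/3L^2$ points with no representative.

For $j\in J$, let $\ell_j$ be the length of the $j$-th spare cylinder in $\lambda$. Inside each of the two paths, lay out one large window of $3\ell_j$ points and two small windows of $P$ points for every $j\in J$, with a gap of $P$ points before and after each window. For each $j$ and each row, choose two points $\ell_j$ steps apart in the large window that lie in the two corresponding small windows of the other row. Multiply by their transposition. These multiplications cut off a cycle of length $\ell_j$ in each row for every $j\in J$, and we declare these cycles distinguished.

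Call a point \textit{free} if it lies on no distinguished cycle of either row. Every undistinguished cycle contains a free point. Indeed, such a cycle contains a representative, which is free, or is one of the discarded cylinders, or contains a gap. In the last two cases it meets a gap of the other row, by (G1).

Both rows are even, so their numbers of undistinguished cycles have the same parity. If both numbers exceed one, then some two free points lie on different cycles in both rows, and we multiply by their transposition. If one number is $1$ and the other is at least $3$, take free points on three different cycles. One of the two $3$-cycles on these points joins the three cycles and keeps the single cycle of the other row in one piece, and we multiply by it. After $O(L^2)$ such steps we reach a diagram of type $\lambda$.
\end{proof}

Call an opened pair \textit{regular} if it satisfies the conclusion of Lemma \ref{repair}, and give it the value of $\cC$ at any of the stable diagrams in that lemma. By Proposition \ref{local}, this value is well defined, and regular pairs at bounded distance have the same value.

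\begin{proposition}\label{global}
For each $c\in A_n$ there is a set $\cG(c,\epsilon)$ of at most two classes such that $[s]\in\cG(a'a^{-1},\epsilon)$ for all but a negligible fraction of the diagrams $s=(a,a')$ of type $\lambda$. Each class in $\cG(c,\epsilon)$ is the class of an admissible diagram.
\end{proposition}

\begin{proof}
Let $p=(a,a')$ be uniform in $A_n^2$. A \textit{marking} $\omega$ consists of independent uniform points $x_i,x_i'$ for $1\le i\le K$. Put $y_i=a^{p_i}(x_i)$ and $y_i'=a'^{\,p_i}(x_i')$.

We call $\omega$ \textit{valid} if these $4K$ points are distinct, and if each path from $x_i$ to $y_i$ in the first row, or from $x_i'$ to $y_i'$ in the second, has $p_i+1$ points and contains none of the other marked points. In that case
\[ p^\omega=p\prod_i(x_i\ y_i)(x_i'\ y_i') \]
is an opened pair, with these paths (minus their initial points) closed up as distinguished cycles. Two markings are \textit{compatible} if their union satisfies the same conditions.

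Suppose that both rows of $p$ have at most $L^2$ cycles, which fails with negligible probability. Since $K^2P/n=o(1)$, a random marking is valid with probability $1-o(1)$. It is also compatible with any given valid marking with probability $1-o(1)$.

An opened pair equals $p^\omega$ for at most $\prod_{i\ge1}(np_i)^2$ choices of $(p,\omega)$. Indeed, $(p,\omega)$ is recovered from the points $y_i\in C_i$, $y_i'\in C_i'$, $x_i$ and $x_i'$. There are $(n!/2)^2n^{2K}$ choices of $(p,\omega)$ in all. By Lemma \ref{repair}, the probability that $\omega$ is valid and $p^\omega$ is not regular is therefore negligible.

\smallskip\noindent\textit{Step 1: changing the marking.} Two compatible markings are joined by a sequence of $K+1$ valid markings, obtained by changing one index at a time. Consecutive opened pairs in this sequence are at distance at most $8$. Let $\Delta(p)$ be the probability that two independent markings are compatible and that some opened pair in their sequence is not regular. Each intermediate marking is uniformly distributed, so $\E\Delta(p)$ is negligible.

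Given any two valid markings, at least half of all markings are compatible with both. Hence two independent markings are valid, but fail to give regular pairs with the same value, with probability at most $4\Delta(p)$. It follows that there is a value $\cC^*(p)$ such that
\begin{equation}\label{majority}
\Pr\nolimits_\omega\big(\omega\text{ is valid, but }p^\omega\text{ is not regular with value }\cC^*(p)\big)\le8\Delta(p).
\end{equation}

\smallskip\noindent\textit{Step 2: changing the pair.} Call $p$ \textit{typical} if its rows have at most $L^2$ cycles and $\Delta(p)<1/100$. Atypical pairs have negligible density. Let $h$ be a $3$-cycle, and suppose that $p$ and $ph$ are typical. With probability $1-o(1)$, a marking $\omega$ is valid for $p$ and its paths avoid the support of $h$. It is then valid for $ph$, and $(ph)^\omega=p^\omega h$. By \eqref{majority}, we conclude that $\cC^*(ph)=\cC^*(p)$.

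Now let $g\in A_n$ be uniform and independent of $p$, and write it in some fixed way as a product of at most $n$ three-cycles. Given $g$, each pair on the resulting path from $p$ to $pg$ is uniform. So all of these pairs are typical, and $\cC^*(p)=\cC^*(pg)$, except with negligible probability. Given $c=a'a^{-1}$, the pairs $p$ and $pg$ are independent and identically distributed. Let $\cG(c,\epsilon)$ be the most likely value of $\cC^*(p)$ given $c$. Then the event that $\omega$ is valid, but $p^\omega$ is not regular with value $\cG(c,\epsilon)$, has negligible probability.

\smallskip\noindent\textit{Step 3: returning to type $\lambda$.} Let $s$ be a stable diagram, viewed as an opened pair. Choose $y_i\in C_i$, $y_i'\in C_i'$, $x_i$ and $x_i'$ uniformly. By (G1), with probability $1-O(K^2P/n)$ these points are distinct, each $C_i$ with $i\ge1$ contains only $y_i$ among them, and each $C_i'$ contains only $y_i'$. Every such choice expresses $s$ as $p^\omega$ with $\omega$ valid. So $s$ arises from at least $\frac12\prod_{i\ge1}(np_i)^2$ choices of $(p,\omega)$.

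It follows that the fraction of diagrams of type $\lambda$ that are stable and have $\cC(s)\ne\cG(c,\epsilon)$ is at most $2n^4$ times the negligible probability in Step 2. Since $[s]\in\cC(s)$, the proposition follows from \eqref{stable}.
\end{proof}

\section{Counting $\SL$-orbits}

Let $\cX$ be the set of transitive pairs whose class lies in neither $\cG(c,+)$ nor $\cG(c,-)$, where $c$ is the commutator of the pair. This is a union of classes. Propositions \ref{reduction} and \ref{global} give
\begin{equation}\label{small}
|\cX|\le e^{-\Omega(L^{5/3})}(n!)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}]
A permutation of type $\kappa$ has a centralizer of order $z_\kappa\le k!\,n^k=e^{O(L^{3/2})}$. Averaging \eqref{small} over the conjugacy class, we find a permutation $c$ of type $\kappa$ with the following property: all but $e^{-\Omega(L^{5/3})}n!$ of the transitive pairs with commutator $c$ lie in at most four classes, namely those of $\cG(c,\pm)$. The origamis in the theorem are the orbits of the centralizer of $c$ on the transitive pairs with commutator $c$.

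Let $G$ be $\Sym_n$ or $A_n$, let $\tilde G$ be its double cover, and let $\tilde c$ be either lift of $c$. By the Frobenius formula, the number of pairs in $G^2$ with lifted commutator $\tilde c$ is
\[ \frac{|G|}{2}\sum_{\chi\in\operatorname{Irr}\tilde G}\frac{\chi(\tilde c)}{\chi(1)}. \]
By (F5), the nonlinear characters contribute $o(1)$ to the sum. For the split and spin characters we use here the bound $|\chi(\tilde c)|\le\sqrt{2z_\kappa}$. So the number of pairs is $(1+o(1))n!$ for $G=\Sym_n$, and $(\frac14+o(1))n!$ for $G=A_n$.

An intransitive pair preserves one of at most $2^k$ unions of cycles of $c$. Applying the Frobenius formula and (F5) to this set and to its complement, we see that there are $O(2^k(2^kk!)^2(n-1)!)=o(n!)$ intransitive pairs with commutator $c$.

The transitive pairs with commutator $c$ thus split into four unions of classes, according to the lift $\tilde c$ and to whether the pair lies in $A_n^2$. Two of these sets have size $(\frac14+o(1))n!$, and two have size $(\frac34+o(1))n!$. Each must contain one of our at most four classes. Hence each contains exactly one, and this class fills it up to $e^{-\Omega(L^{5/3})}n!$ pairs.

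The proportion of pairs in $\Sym_n^2$ that are transitive and imprimitive is $e^{-\Omega(n)}$ \cite{D}. By conjugation invariance, there are $o(n!)$ such pairs with commutator $c$, so the four classes have primitive monodromy groups. Each class contains a pair in which $a$ has admissible type, so that some power of $a$ is a cycle of prime length at most $2P$. By Jordan's theorem, the monodromy group contains $A_n$. In particular, the centralizer of $c$ acts freely on the union of the four classes.

If every $\kappa_i$ is odd, exactly one lift of $c$ has odd order. The two lifts are then not conjugate, so the centralizer preserves each of the four classes. We obtain four $\SL$-orbits, of sizes $(\frac14+o(1))n!/z_\kappa$ and $(\frac34+o(1))n!/z_\kappa$. By Section 2, they are distinguished by monodromy and spin parity.

If $c$ has a cycle of even length, then this cycle and the product of the other cycles are disjoint odd permutations, so their lifts anticommute. Conjugation by this cycle therefore interchanges the two lifts of $c$, and we obtain two orbits.

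In both cases at most $e^{-\Omega(L^{5/3})}n!$ origamis remain. Since $z_\kappa=e^{O(L^{3/2})}$, they form a proportion less than $\exp(-L^{3/2})$.
\end{proof}

To pass to minimal origamis, we need to know that they make up a polynomial fraction of all one-vertex origamis. The bound in \cite{AMN} is too small for this purpose, but a greedy construction suffices.

\begin{lemma}\label{count}
For odd $n\ge11$, there are at least $(n-7)!/n$ minimal origamis with $n$ squares.
\end{lemma}

\begin{proof}
Take $a=(1\ 2\ \cdots\ n)$, so that the squares form a ring. We construct $(n-7)!$ different $n$-cycles $b$ for which the origami has one vertex. This suffices, because the centralizer of $a$ has order $n$.

Let $t_x$ be the point between the top edges of squares $x$ and $x+1$, and let $s_y$ be the point between the bottom edges of squares $y$ and $y+1$. Gluing top edge $x$ to bottom edge $y=b(x)$ joins $t_{x-1}$ to $s_{y-1}$ and $t_x$ to $s_y$. The cycles of the resulting graph on $2n$ points are the vertices of the origami.

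We glue the top edges in the order $x=1,2,\dots,n$. When $x<n$, the point $t_x$ is isolated just before $x$ is glued. So the gluing closes a cycle of the graph only if the path ending at $t_{x-1}$ has its other end at the left side of $y$. At most one bottom edge is \textit{forbidden} in this way. At most one other choice of $y$ closes a cycle of $b$.

Call an unglued bottom edge a \textit{loop} if its two sides are the two ends of one path. A loop is never forbidden, and it remains a loop until it is glued. Gluing to a loop does not change which edge is forbidden.

Begin with $b(1)=4$, $b(2)=6$ and $b(3)=8$. This makes the bottom edges $5$ and $7$ loops, and we reserve them. For $x=4,\dots,n-4$, choose an unreserved bottom edge that closes no cycle of either kind. When $m$ unreserved edges remain, there are at least $m-2$ choices. This gives at least $(n-7)!$ possibilities.

Two unreserved edges $y_1,y_2$ remain, and we may assume that $y_1$ is not forbidden. Assign $y_1$ to one of the top edges $n-3,n-2$, and then $y_2$ to one of $n-1,n$, in each case without closing a cycle of $b$. Assign the two loops to the other two top edges so that $b$ is an $n$-cycle.

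Performing these last gluings in order, we close no cycle of the graph before edge $n-1$. At that moment the graph consists of four paths. The last two gluings join the isolated point $t_{n-1}$ to the path of the remaining loop and to a third path. So the origami has at most two vertices. Since $n$ is odd and the commutator is even, the number of vertices is odd, and hence equals one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An origami in $\cH(2g-2)$ with $n=2g-1$ squares has a single vertex. The first paragraph of the theorem is therefore the case $\kappa=(n)$ of Theorem \ref{general} and its proof, with $z_\kappa=n$.

For a minimal origami, $a$ and $b$ are $n$-cycles with $n$ odd, so the monodromy group lies in $A_n$. At most $e^{-\Omega(L^{5/3})}n!$ minimal origamis thus lie outside the two giant orbits with monodromy group $A_n$. By Lemma \ref{count}, they form a proportion at most $n^8e^{-\Omega(L^{5/3})}\le\exp(-L^{3/2})$ of all minimal origamis.
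\end{proof}

What remains of the conjecture in \cite{AMN} is a question about the exceptional set alone. That set does contain orbits in some genera, for instance those with monodromy group $M_{11}$ reported in \cite{AMN}. We do not know whether $N_g$ is bounded when $2g-1$ is prime.

\end{document}
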